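\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\E}{\mathbb E}
\newcommand{\bu}{\mathbf u}
\newcommand{\bD}{\mathbf D}
\newcommand{\bW}{\mathbf W}
\newcommand{\bM}{\mathbf M}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\row}{row}
\DeclareMathOperator{\col}{col}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Do Schottky surfaces have superlinearly many resonances in a strip?}
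\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the answer is yes for every non-elementary convex co-compact hyperbolic surface whose group has algebraic traces. For such a surface, a fixed vertical strip contains at least $cT\log T$ distinct resonances up to height $T$, for all large $T$. There is a corresponding bound in windows of height $T^\theta$. These surfaces are dense in moduli space, they include all those defined by subgroups of arithmetic groups, and the dimension of the limit set is unrestricted. The previously known lower bound was sublinear and held only along a sequence of heights.
\end{abstract}

\tableofcontents

\section{Introduction}

A wave on a hyperbolic surface of infinite area leaks out through the ends, and the resonances record the frequencies and rates with which it does so. The resonances in a fixed vertical strip are those whose lifetimes stay bounded below at high frequency, and one would like to know how many there are.

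Let $X=\Gamma\backslash\mathbb H^2$ be a convex co-compact hyperbolic surface of infinite area, and let $\delta<1$ be the Hausdorff dimension of the limit set of $\Gamma\subset \mathrm{PSL}_2(\R)$. The resonances are the poles of the meromorphic continuation of $(\Delta_X-s(1-s))^{-1}$. They lie in $\Re s\le\delta$. Put
\[
\cN(A,T)=\#\{\text{distinct resonances } s:\ \Re s\ge -A,\ |\Im s|\le T\}.
\]
If $X$ is a hyperbolic cylinder, the resonances lie on a lattice and $\cN(A,T)$ grows linearly in $T$.

When $\Gamma$ is non-elementary, so that $\delta>0$, many more resonances are expected. Zworski \cite{Z} and Guillop\'e, Lin and Zworski \cite{GLZ} proved the upper bound $O(T^{1+\delta})$, with multiplicities. The fractal Weyl conjecture \cite{LSZ} predicts that this is sharp for large $A$. The upper bound has been improved several times in narrow strips (see \cite{N2,D,S1,C,S2}).

Much less is known in the other direction. Guillop\'e and Zworski \cite{GZ} showed that for each $\epsilon>0$ there is a strip in which the number of resonances, with multiplicities, is not $O(T^{1-\epsilon})$. Jakobson and Naud obtained lower bounds in logarithmic regions \cite{JN1}, and found explicit strips containing infinitely many resonances \cite{JN2}, with better results for subgroups of arithmetic groups. To our knowledge the sublinear estimate is still the best published lower bound in a strip, even for subgroups of $\mathrm{PSL}_2(\mathbb Z)$; compare the discussions in \cite{N2,D}.

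This leaves open a basic question. Does a surface with chaotic trapping have more resonances in a strip than a cylinder, or even as many?

Call $X$ \emph{algebraic} if the trace of every element of $\Gamma$ is an algebraic number. This holds when $\Gamma$ is contained in an arithmetic Fuchsian group. It also holds when $\Gamma$ is generated by rational matrices, so algebraic surfaces are dense in every moduli space. For these surfaces we answer the question.

\begin{theorem}\label{main}
Let $X$ be a non-elementary, algebraic, convex co-compact hyperbolic surface of infinite area. There are $A,c,T_0>0$ such that
\[
\cN(A,T)\ge c\,T\log T\qquad\text{for all } T\ge T_0 .
\]
\end{theorem}

These resonances are present at every height, in the following sense.

\begin{theorem}\label{local}
Let $X$ be as in Theorem \ref{main} and let $0<\theta\le1$. There are $A,c,T_0>0$ such that, for $T\ge T_0$ and $T^\theta\le H\le T$, the set
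\[
\{s:\ \Re s\ge -A,\ |\Im s-T|\le H\}
\]
contains at least $cH\log T$ distinct resonances.
\end{theorem}

Theorem \ref{main} follows by applying Theorem \ref{local} with $T$ and $H$ both replaced by $T/2$. We do not reach the conjectured exponent $1+\delta$, we make no attempt to optimize $A$, and the question remains open for surfaces with transcendental traces.

\medskip

Section \ref{description} describes the resonances and the length spectrum, and introduces a Hankel operator built from the lengths. Section \ref{counting} states three propositions about this operator, deduces Theorem \ref{local}, and then proves the propositions. The appendices contain the trace formula, the arithmetic of the lengths, and a partition lemma.

\medskip

We close with an informal account of the proof. The trace formula identifies a weighted sum of point masses at the lengths of closed geodesics with the exponential sum $\sum_\rho e^{\rho z}$ over the zeros of the Selberg zeta function. Put $z=x+y$ with $x,y\in[L,2L]$. Each exponential then becomes a kernel of rank one. On the other side, each length $\ell$ becomes the reflection $x\mapsto\ell-x$. At frequencies up to $T$, a single reflection can have rank of order $TL$, and we may take $L$ to be a small multiple of $\log T$. So the theorem holds unless the reflections add up to an operator of much smaller rank.

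Such a collapse does happen for the cylinder, whose lengths form an arithmetic progression. For an algebraic surface, the lengths can be sorted by the quadratic extension in which $e^{\ell/2}$ lies, and there are no additive relations between different classes. This suggests a fourth moment argument. The difficulty is that very little is known about the multiplicities of the lengths. A few classes, each rich in internal relations, might dominate every moment.

We get around this by rescaling the rows and columns of the operator, which does not increase its rank. The weights minimize a convex functional in which a large singular value contributes only its logarithm. After this rescaling we can show that either the small singular values of the classes, or the large ones, force a rank of order $TL$.

\section{Acknowledgements}

Several ideas used below are borrowed. The link between the rank of a Hankel matrix and the number of terms in an exponential sum goes back to Prony and Kronecker. Alp\"oge and Furman \cite{AF} count zeros of the Riemann zeta function by applying a rank--trace inequality to a compression of the explicit formula; see also \cite{W} for distinct zeros. Rescaling a matrix before applying such an inequality is the method of Barak, Dvir, Wigderson and Yehudayoff \cite{BDWY}, extended to block matrices in \cite{DGOS}. The convexity of a log-determinant in the logarithms of the weights is used in a similar way by Barthe \cite{Ba}.

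Independence of lengths from different quadratic fields appears, for the modular group, in Rudnick \cite{R}. Exponential separation of lengths for algebraic groups appears in Dolgopyat and Jakobson \cite{DJ}. The construction in Appendix \ref{appblocks} is a quantitative form of a standard one from Borel combinatorics \cite{KST}.

\section{Description of the resonances and the lengths}\label{description}

From now on $X$ is as in Theorem \ref{main}.

\subsection{The zeta function and the trace formula}

The Selberg zeta function is
\[
Z(s)=\prod_{\gamma}\prod_{j\ge0}\bigl(1-e^{-(s+j)\ell(\gamma)}\bigr),\qquad \Re s>\delta,
\]
where $\gamma$ runs over the primitive oriented closed geodesics. We use the following published facts.

\begin{itemize}
\item[(F1)] The function $Z$ extends to an entire function of order at most $2$, with no zeros in $\Re s>\delta$. Its non-real zeros are exactly the non-real resonances \cite{PP}, \cite[Chapter 10]{Bo}.
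\item[(F2)] There is $\beta<\delta$ such that $\#\{\gamma:\ell(\gamma)\le x\}=\mathrm{li}(e^{\delta x})+O(e^{\beta x})$ \cite{N1}.
\item[(F3)] The group $\Gamma$ is a Schottky group, and so is free. A closed geodesic of length $\ell$ is represented by a word with $O(\ell)$ letters in the Schottky generators \cite[Chapter 15]{Bo}.
\end{itemize}

By (F1), the nonzero zeros satisfy $\sum|\rho|^{-3}<\infty$. In particular there are $O(T^3)$ zeros with $|\rho|\le T$. The set of zeros is symmetric under complex conjugation.

By a \emph{length} we mean a number $\ell=j\ell(\gamma)$ with $j\ge1$. Put
\[
\Lambda(\ell)=\frac1{1-e^{-\ell}}\sum_{(j,\gamma):\,j\ell(\gamma)=\ell}\ell(\gamma),
\]
and let $\Lambda$ vanish at all other real numbers. If $\ell_0$ is the shortest length, then
\begin{equation}\label{Lambda}
\Lambda(\ell)\ge\ell_0\ \text{ for every length }\ell,\qquad \sum_{\ell\le x}\Lambda(\ell)=O(e^{x}),
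\end{equation}
the second bound following from (F2). We need the following form of the trace formula of \cite{GZ}. A short derivation is given in Appendix \ref{apptrace}.

\begin{lemma}\label{trace}
For $f\in C_c^\infty((0,\infty))$,
\[
\sum_\ell\Lambda(\ell)f(\ell)=\sum_{\rho}\int f(t)e^{\rho t}\,dt ,
\]
where $\rho$ runs over the zeros of $Z$ with multiplicity.
\end{lemma}

\subsection{Sorting the lengths into classes}

The hypothesis that $X$ is algebraic enters only through the next lemma, which is proved in Appendix \ref{apparith}.

\begin{lemma}\label{arith}
There are an integer $r\ge1$, constants $C_0,h_0>0$, and subgroups $G_\alpha\subset\R$, each with a height function $\hgt:G_\alpha\to[0,\infty)$, such that the following hold.
\begin{itemize}
\item[(i)] Every length $\ell$ lies in some $G_\alpha$, and $\hgt(\ell)\le C_0\ell$.
\item[(ii)] The sum of the groups $G_\alpha$ is direct.
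\item[(iii)] Each $G_\alpha$ embeds as a subgroup in a real normed space of dimension at most $r$, in such a way that $\hgt$ is the norm. Moreover $\hgt(v)\ge h_0$ for $v\ne0$.
\item[(iv)] Let $x\ge1$. If $v\ne0$ is a sum of at most four elements of $\bigcup_\alpha G_\alpha$, each of height at most $x$, then $|v|\ge e^{-C_0x}$.
\item[(v)] For large $L$, at least $L^{r+1}$ of the groups $G_\alpha$ contain a length in $[3L-1,3L]$.
\end{itemize}
\end{lemma}

Comparison of volumes in (iii) gives a packing bound. If a subset $V$ of $G_\alpha$ has all heights at most $b$ and all mutual distances at least $a$, then
\begin{equation}\label{packing}
\#V\le(1+2b/a)^r .
\end{equation}

\subsection{The Hankel operator and its blocks}

Fix $\theta$, let $T^\theta\le H\le T$, and put
\[
L=\varepsilon\log T,\qquad I=[L,2L),\qquad R=4C_0L,\qquad \kappa=5^r .
\]
All statements below are for $T$ large in terms of $X$, $\theta$ and $\varepsilon$, uniformly in $H$. In a bound of the form $e^{CL}$, the constant $C$ may change from line to line but depends only on $X$. Only finitely many such bounds occur, so we can fix $\varepsilon>0$ so small that all of them satisfy
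\begin{equation}\label{eps}
e^{CL}\le T^{\theta/4}\le H^{1/4}.
\end{equation}
From now on $\alpha$ ranges over the indices for which $G_\alpha$ contains a length in $[2L,4L]$. There are at most $e^{CL}$ of them.

A function on $I$ is \emph{tame} if it is a step function with at most $e^{CL}$ jumps and is bounded by $e^{CL}$. A real function $K$ on $I\times I$ is an \emph{even $\alpha$-kernel} if
\begin{itemize}
\item $K(x,y)=0$ unless $y=v+x$ with $v\in G_\alpha$ and $\hgt(v)\le CL$, and
\item each of the functions $x\mapsto K(x,v+x)$ is tame.
\end{itemize}
An \emph{odd $\alpha$-kernel} is defined in the same way, with $v-x$ in place of $v+x$. Kernels are extended by zero outside $I\times I$. They are multiplied as matrices, and they act on $L^2(\R)$ by
\[
(Kf)(x)=\sum_yK(x,y)f(y).
\]
An $\alpha$-kernel is thus a finite sum of translations, or of reflections, multiplied by tame functions. Its operator norm is at most $e^{CL}$. For sums of products of such kernels we write
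\begin{gather*}
\row K(x)=\sum_yK(x,y)^2,\qquad \col K(y)=\sum_xK(x,y)^2,\\
\|K\|_\tau^2=\int_I\row K=\int_I\col K .
\end{gather*}
The two integrals agree because translations and reflections preserve Lebesgue measure.

Given bounded real functions $\phi,\psi$ on $I$, our Hankel operator is
\begin{equation}\label{defM}
M=\sum_\alpha M_\alpha,\qquad
M_\alpha(x,y)=e^{\phi(x)}\,\Lambda(x+y)\,1_{G_\alpha}(x+y)\,e^{\psi(y)} .
\end{equation}
If $e^\phi$ and $e^\psi$ are tame, then $M_\alpha$ is an odd $\alpha$-kernel.

We will want to separate the large singular values of $M_\alpha$ from the small ones. A spectral projection of $M_\alpha M_\alpha^*$ may involve translations of arbitrarily large height, and for these Lemma \ref{arith}(iv) is of no use. We therefore divide the rows into finite blocks. The next lemma is proved in Appendix \ref{appblocks}.

\begin{lemma}\label{blocks}
For each $\alpha$ there is a map $z_\alpha:I\to I$ such that $z_\alpha(x)-x$ is a tame function with values in $\{v\in G_\alpha:\hgt(v)\le R\}$. If $z\ne z'$ are values of $z_\alpha$ and $z-z'\in G_\alpha$, then $\hgt(z-z')>R$.
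\end{lemma}

We call the fibres of $z_\alpha$ the \emph{$\alpha$-blocks}, and the values of $z_\alpha$ their \emph{centres}. By \eqref{packing} a block has $O(L^r)$ points. We write $\int_\alpha\cdots dB$ for the integral over the $\alpha$-blocks with respect to Lebesgue measure on their centres. Since $z_\alpha$ is a piecewise translation,
\begin{equation}\label{disint}
\int_\alpha\sum_{x\in B}f(x)\,dB=\int_If(x)\,dx .
\end{equation}

Say that $y\in I$ is \emph{adjacent} to an $\alpha$-block $B$ if $x+y$ is a length in $G_\alpha$ for some $x\in B$. The centre $z$ of $B$ then satisfies $z+y\in G_\alpha$ and $\hgt(z+y)\le2R$. By \eqref{packing},
\begin{equation}\label{overlap}
\text{each $y$ is adjacent to at most $\kappa$ of the $\alpha$-blocks.}
\end{equation}

Let $M_B$ be the finite submatrix of $M_\alpha$ with rows in $B$ and columns adjacent to $B$. For a function $f:[0,\infty)\to[0,1]$, let $f[\alpha]$ be the block diagonal kernel with blocks $f(M_BM_B^*)$. By \eqref{disint}, its norm on $L^2(\R)$ is at most $\sup f$. If $e^\phi$ and $e^\psi$ are tame, then $M_B$ changes at most $e^{CL}$ times as the centre of $B$ moves through $I$. In that case $f[\alpha]$ is an even $\alpha$-kernel and $f[\alpha]M_\alpha$ is an odd one.

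Finally, let $Y_\alpha=f[\alpha]M_\alpha$ with $f(t)=(1+t)^{-1/2}$, and put
\begin{equation}\label{defD}
D_1=\sum_\alpha\row Y_\alpha,\qquad D_2=\sum_\alpha\col Y_\alpha,\qquad m=\int_ID_1=\int_ID_2 .
\end{equation}

\section{Counting of resonances, proof of Theorem \ref{local}}\label{counting}

Let $\Pi$ be the orthogonal projection of $L^2(\R)$ onto the frequencies $\xi$ with $\bigl||\xi|-T\bigr|\le H/3$. It commutes with translations and reflections. It is given by convolution with a real even function $k_\Pi$, where
\begin{equation}\label{kPi}
k_\Pi(0)=\omega:=\frac{2H}{3\pi},\qquad |k_\Pi(u)|\le\min(H,|u|^{-1}).
\end{equation}
We write $\|\cdot\|_2$ for the Hilbert--Schmidt norm, and
\[
F\simeq F'\quad\text{if}\quad\|F-F'\|_2\le e^{CL}.
\]
This relation is preserved under sums of $e^{CL}$ terms and under multiplication by operators of norm at most $e^{CL}$. By \eqref{eps}, the errors it allows are $o(\omega^{1/2})$.

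\subsection{Rank estimates and proof of Theorem \ref{local}}

The theorem rests on three propositions, whose proofs are postponed to Section \ref{proofs}. The first bounds the rank of $M\Pi$ by a number of zeros. Put $A=3/\varepsilon$, and let $\cN$ be the number of distinct zeros of $Z$ in the region
\begin{equation}\label{region}
\Re s\ge-A,\qquad \bigl||\Im s|-T\bigr|\le H .
\end{equation}

\begin{proposition}\label{lowrank}
If $e^\phi$ and $e^\psi$ are tame, then $M\Pi\simeq F$ for some operator $F$ of rank at most $\cN$.
\end{proposition}

The second lets us compute with kernels in the presence of $\Pi$.

\begin{proposition}\label{cutoff}
Let $K$ be a sum of at most $e^{CL}$ terms of the same parity, each of which is an $\alpha$-kernel or the product of an $\alpha$-kernel and an $\alpha'$-kernel. The indices may vary from term to term. Then
\[
K\Pi\simeq\Pi K,\qquad \|K\Pi\|_2^2=\omega\|K\|_\tau^2+O(e^{CL}).
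\]
If an $\alpha$-kernel $P$ is an orthogonal projection, then there is an orthogonal projection $p\simeq P\Pi$ with $\rank p=\omega\|P\|_\tau^2+O(e^{CL})$.
\end{proposition}

The third provides the weights.

\begin{proposition}\label{scaling}
Fix $0<\eta<1$. For large $L$ there are $\phi,\psi$, with $e^\phi$ and $e^\psi$ tame, such that
\[
m\ge\frac{\eta L}{100},\qquad \int_ID_1^2\le400\eta^2L,\qquad \int_ID_2^2\le400\eta^2L .
\]
\end{proposition}

\begin{remark}
The integrals of $D_1^2$ and $D_2^2$ will bound all interactions between different classes. They are quadratic in $\eta$, while the lower bound for $m$ is linear.
\end{remark}

We also need three short lemmas. The first is a stable form of the usual rank--trace inequality.

\begin{lemma}\label{ranklemma}
If $W=F+E$ is a Hilbert--Schmidt operator and $F$ has finite rank, then
\[
\|W\|_2\le(\rank F)^{1/4}\,\|W^*W\|_2^{1/2}+\|E\|_2 .
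\]
\end{lemma}

\begin{proof}
Let $Q$ be the orthogonal projection onto the range of $F$. Then
\[
\|QW\|_2^2=\tr(QWW^*)\le(\rank F)^{1/2}\|W^*W\|_2,
\]
while $(1-Q)W=(1-Q)E$.
\end{proof}

\begin{lemma}\label{orth}
For each $\alpha$ let $K_\alpha$ be an $\alpha$-kernel, all of the same parity. Then
\begin{align}
\sum_{\alpha\ne\alpha'}\|K_\alpha^*K_{\alpha'}\|_\tau^2&\le\int_I\Bigl(\sum_\alpha\row K_\alpha\Bigr)^2,\label{o1}\\
\Bigl\|\sum_\alpha K_\alpha^*K_\alpha\Bigr\|_\tau^2&\le\sum_\alpha\|K_\alpha^*K_\alpha\|_\tau^2+\int_I\Bigl(\sum_\alpha\col K_\alpha\Bigr)^2.\label{o2}
\end{align}
If the $K_\alpha$ are odd and $K=\sum_\alpha K_\alpha$, then also
\begin{equation}\label{o3}
\|K\|_\tau^2=\sum_\alpha\|K_\alpha\|_\tau^2,\qquad
\|K^*K\|_\tau^2=\Bigl\|\sum_\alpha K_\alpha^*K_\alpha\Bigr\|_\tau^2+\sum_{\alpha\ne\alpha'}\|K_\alpha^*K_{\alpha'}\|_\tau^2 .
\end{equation}
\end{lemma}

\begin{proof}
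We have $(K_\alpha^*K_{\alpha'})(y,y')=\sum_xK_\alpha(x,y)K_{\alpha'}(x,y')$. In a nonzero term, $y=v\pm x$ and $y'=v'\pm x$ with $v\in G_\alpha$ and $v'\in G_{\alpha'}$, so that $y'-y=v'-v$.

Suppose $\alpha\ne\alpha'$. By Lemma \ref{arith}(ii), the difference $y'-y$ determines $v$ and $v'$, so at most one $x$ contributes to each entry. Hence
\[
\|K_\alpha^*K_{\alpha'}\|_\tau^2=\int_I\row K_\alpha\cdot\row K_{\alpha'},
\]
which gives \eqref{o1}. Since $G_\alpha\cap G_{\alpha'}=\{0\}$, the supports of $K_\alpha^*K_\alpha$ and $K_{\alpha'}^*K_{\alpha'}$ meet only on the diagonal. The entries there are $\col K_\alpha$ and $\col K_{\alpha'}$, and \eqref{o2} follows.

In the odd case, $v=x+y$ and $v'=x+y'$ are positive. So the $K_\alpha$ have disjoint supports. Also, for $\alpha\neq\alpha'$, on the support of $K_\alpha^*K_{\alpha'}$ the number $y'-y$ has a negative component in $G_\alpha$, a positive component in $G_{\alpha'}$, and no others. These supports are therefore disjoint for distinct ordered pairs, and disjoint from the support of $\sum_\alpha K_\alpha^*K_\alpha$. This proves \eqref{o3}.
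\end{proof}

\begin{lemma}\label{compare}
Let $K_\alpha=f[\alpha]M_\alpha$. Suppose that $(1+t)f(t)^2\le\mu$ and $tf(t)^2\le\mu'$ for all $t\ge0$. Then
\[
\row K_\alpha\le\mu\row Y_\alpha,\qquad \col K_\alpha\le\mu\col Y_\alpha,\qquad
\|K_\alpha^*K_\alpha\|_\tau^2\le\kappa\mu'\|K_\alpha\|_\tau^2 .
\]
\end{lemma}

\begin{proof}
Let $K_B$ and $Y_B$ be the parts of $K_\alpha$ and $Y_\alpha$ with rows in $B$. The first hypothesis gives $K_BK_B^*\le\mu Y_BY_B^*$ and $K_B^*K_B\le\mu Y_B^*Y_B$. Taking diagonal entries proves the first two claims.

The second hypothesis gives $\|K_B\|^2\le\mu'$. By \eqref{overlap}, the norm of $K_\alpha$ on $\ell^2(I)$, with counting measure, is then at most $(\kappa\mu')^{1/2}$. Apply $K_\alpha^*$ to each column of $K_\alpha$ and integrate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Put
\begin{equation}\label{constants}
a_*=(128\kappa)^{4\kappa},\qquad \eta=\frac{10^{-7}}{\kappa a_*^2},
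\end{equation}
and take $\phi,\psi$ from Proposition \ref{scaling}. It is enough to show that
\begin{equation}\label{goal}
\cN\ge c\,\omega L
\end{equation}
for some $c>0$ depending only on $X$. Indeed, $\omega L$ is a constant multiple of $H\log T$. The zeros are symmetric about the real axis, only finitely many real zeros have $\Re s\ge-A$, and the non-real zeros are resonances.

Define a finite measure $\nu$ on $(0,\infty)$ by
\[
\nu(J)=\sum_\alpha\int_\alpha\#\{\text{singular values of $M_B$ in $J$}\}\,dB,
\]
and for $a>0$ put
\[
n(a)=\nu((a,\infty)),\qquad b(a)=\int_{(0,a]}s^2\,d\nu(s),\qquad q(a)=b(a)+a^2n(a).
\]
Then
\begin{equation}\label{q}
q(a)=\int_0^a2t\,n(t)\,dt,\qquad q(1)\ge\int\frac{s^2}{1+s^2}\,d\nu(s)=m\ge\frac{\eta L}{100}.
\end{equation}

We split each $M_\alpha$ at level $a$ by setting
\[
P_\alpha^a=1_{(a^2,\infty)}[\alpha],\qquad N^a_\alpha=(1-P^a_\alpha)M_\alpha,\qquad N^a=\sum_\alpha N^a_\alpha .
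\]
Thus $\sum_\alpha\|P^a_\alpha\|_\tau^2=n(a)$ and, by \eqref{o3}, $\|N^a\|_\tau^2=b(a)$. Let $p^a_\alpha\simeq P^a_\alpha\Pi$ be the projections given by Proposition \ref{cutoff}. Since $M_\alpha\Pi\simeq\Pi M_\alpha\Pi$, we have
\begin{equation}\label{split}
M\Pi-N^a\Pi\simeq\sum_\alpha p^a_\alpha M_\alpha\Pi .
\end{equation}
The same proposition gives
\begin{equation}\label{sizes}
\sum_\alpha\rank p^a_\alpha=\omega n(a)+o(\omega),\qquad \|N^a\Pi\|_2^2=\omega b(a)+o(\omega).
\end{equation}
There are two cases.

\medskip
\noindent\textbf{1.} \emph{Suppose that $a^2n(a)\le q(a)/(8\kappa)$ for some $a\in[1,a_*]$.} In this case the small singular values supply the rank. Write $b=b(a)$. We have $b\ge7q(a)/8$, so
\begin{equation}\label{case1}
n(a)\le\frac{b}{7\kappa a^2},\qquad b\ge\frac{\eta L}{200}.
\end{equation}
Lemma \ref{compare} applies to $N_\alpha^a$ with $\mu=2a^2$ and $\mu'=a^2$. Together with Lemma \ref{orth} and Proposition \ref{scaling}, it gives
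\[
\|(N^a)^*N^a\|_\tau^2\le\kappa a^2b+4a^4\int_I(D_1^2+D_2^2)\le\kappa a^2b+3200a^4\eta^2L\le2\kappa a^2b .
\]
The last step uses \eqref{constants} and \eqref{case1}. By Proposition \ref{cutoff}, the operator $W=N^a\Pi$ therefore satisfies
\[
\|W\|_2^2=\omega b+o(\omega),\qquad \|W^*W\|_2^2\le2\kappa a^2\omega b+o(\omega).
\]
By Proposition \ref{lowrank}, \eqref{split} and \eqref{sizes}, we also have $W\simeq F$ for some $F$ of rank at most $\cN+\omega n(a)+o(\omega)$. Lemma \ref{ranklemma} now gives
\[
\cN+\omega n(a)\ge(1-o(1))\frac{\omega b}{2\kappa a^2}.
\]
By \eqref{case1} it follows that $\cN\ge\omega b/(3\kappa a^2)$, and this proves \eqref{goal}.

\medskip
\noindent\textbf{2.} \emph{Suppose that $a^2n(a)>q(a)/(8\kappa)$ for all $a\in[1,a_*]$.} In this case the large singular values supply the rank. By \eqref{q}, $q'(a)\ge q(a)/(4\kappa a)$ almost everywhere on $[1,a_*]$, so $q(a_*)\ge128\kappa\,q(1)$. Writing $n=n(a_*)$, we obtain $a_*^2n\ge16q(1)$. With \eqref{constants} and \eqref{q}, this gives
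\begin{equation}\label{case2}
b(1)\le\frac{a_*^2n}{16},\qquad n\ge\frac{16\eta L}{100a_*^2},\qquad \eta^2L\le\frac{10^{-6}n}{\kappa}.
\end{equation}

We first show that the ranges of the projections $p_\alpha=p^1_\alpha$ are nearly independent. Since $1_{(1,\infty)}(t)\le2t/(1+t)$, we have
\[
\row P^1_\alpha(x)=P_\alpha^1(x,x)\le2\row Y_\alpha(x).
\]
Also $p_\alpha p_{\alpha'}\simeq P^1_\alpha P^1_{\alpha'}\Pi$. Hence \eqref{o1} and Propositions \ref{cutoff} and \ref{scaling} give
\begin{equation}\label{angles}
\sum_{\alpha\ne\alpha'}\|p_\alpha p_{\alpha'}\|_2^2\le4\omega\int_ID_1^2+O(e^{CL}\omega^{1/2})\le1600\,\omega\eta^2L+o(\omega).
\end{equation}
Let $\mathcal K$ be the external orthogonal direct sum of the ranges of the $p_\alpha$, and define $U:\mathcal K\to L^2(\R)$ by $U(f_\alpha)_\alpha=\sum_\alpha f_\alpha$. The left side of \eqref{angles} equals $\|U^*U-1\|_2^2$. Let $Q$ be the spectral projection of $U^*U$ for the interval $[0,1/2)$. By \eqref{case2},
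\begin{equation}\label{rankQ}
\rank Q\le4\|U^*U-1\|_2^2\le\frac{\omega n}{64\kappa}.
\end{equation}
Put $U'=(U^*U)^{-1}(1-Q)U^*$, the inverse being taken on the range of $1-Q$. Then $\|U'\|^2\le2$ and $U'U=1-Q$.

We use $U'$ to recover the separate terms on the right of \eqref{split}. Let $\bM=(p_\alpha M_\alpha\Pi)_\alpha:L^2(\R)\to\mathcal K$. By \eqref{split} with $a=1$, we have $U\bM\simeq M\Pi-N^1\Pi$. Therefore
\begin{equation}\label{recover}
\bM\simeq U'M\Pi+Q\bM-U'N^1\Pi .
\end{equation}

Next we normalize the singular values above $a_*$. Let $f(t)=t^{-1/2}$ for $t>a_*^2$ and $f(t)=0$ otherwise, and put
\[
S=\bigoplus_\alpha f[\alpha],\qquad W_\alpha=f[\alpha]M_\alpha,\qquad \bW=(W_\alpha\Pi)_\alpha:L^2(\R)\to\bigoplus_\alpha L^2(\R).
\]
Then $\|S\|\le1/a_*$. Since $f[\alpha]P^1_\alpha=f[\alpha]$, we have $S\bM\simeq\bW$. Applying $S$ to \eqref{recover} and using Proposition \ref{lowrank}, we find that $\bW=F+E$, where
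\[
\rank F\le\cN+\rank Q,\qquad E\simeq-SU'N^1\Pi .
\]
By \eqref{sizes} and \eqref{case2},
\[
\|E\|_2^2\le\frac{2\omega b(1)}{a_*^2}+o(\omega)\le\frac{\omega n}8+o(\omega).
\]

On the other hand $\sum_\alpha\|W_\alpha\|_\tau^2=n$, so $\|\bW\|_2^2=\omega n+o(\omega)$. Thus
\[
\|\bW\|_2-\|E\|_2\ge\tfrac12(\omega n)^{1/2}.
\]
Lemma \ref{compare} applies to $W_\alpha$ with $\mu=2$ and $\mu'=1$. Since $\bW^*\bW=\Pi\sum_\alpha W_\alpha^*W_\alpha\Pi$, it follows from \eqref{o2} and \eqref{case2} that
\[
\|\bW^*\bW\|_2^2\le\omega(\kappa n+1600\eta^2L)+o(\omega)\le2\kappa\omega n .
\]
Lemma \ref{ranklemma} gives $\cN+\rank Q\ge\omega n/(32\kappa)$. By \eqref{rankQ} we conclude that $\cN\ge\omega n/(64\kappa)$, and \eqref{goal} follows from \eqref{case2}.
\end{proof}

\subsection{The frequency cutoff, the zeros, and the weights}\label{proofs}

\subsubsection{Proof of Proposition \ref{cutoff}}

For an interval $J\subset I$, the bound \eqref{kPi} gives
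\[
\|[\Pi,1_J]\|_2^2=2\int k_\Pi(u)^2\min(|u|,|J|)\,du=O(\log T),
\]
and this is at most $e^L$ for large $T$. Hence $\Pi$ commutes with tame functions up to $\simeq$. It commutes exactly with translations and reflections, so $K\Pi\simeq\Pi K$.

Next, since $k_\Pi*k_\Pi=k_\Pi$,
\[
\|K\Pi\|_2^2=\int_I\sum_{y,y'}K(x,y)K(x,y')\,k_\Pi(y-y')\,dx .
\]
The terms with $y=y'$ give $\omega\|K\|_\tau^2$. In any other nonzero term, $y-y'$ is a nonzero sum of at most four elements of $\bigcup_\alpha G_\alpha$, each of height at most $CL$. By Lemma \ref{arith}(iv) and \eqref{kPi}, $|k_\Pi(y-y')|\le e^{CL}$. These terms therefore contribute $O(e^{CL})$ in all.

For the last assertion put $P'=\Pi P\Pi$. Then $0\le P'\le1$, $P'\simeq P\Pi$, and
\[
\tr P'=\|P\Pi\|_2^2,\qquad \tr(P'-P'^2)=\|(1-\Pi)P\Pi\|_2^2\le e^{CL}.
\]
Let $p=1_{(1/2,1]}(P')$. Since $|t-1_{(1/2,1]}(t)|\le2(t-t^2)$ on $[0,1]$, the trace norm of $P'-p$ is at most $e^{CL}$. So $p\simeq P\Pi$, and $\rank p=\tr p$ has the stated value. \qed

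\subsubsection{Proof of Proposition \ref{lowrank}}

Choose $\chi\in C_c^\infty((-1,1))$ with $\chi(0)=1$, and put
\[
\Omega=\{\xi\in\R:\bigl||\xi|-T\bigr|\le2H/3\},\qquad g(u)=\frac{\chi(u)}{2\pi}\int_\Omega e^{i\xi u}\,d\xi .
\]
Write $\tilde g(s)=\int g(u)e^{su}du$, and similarly for $\chi$. For every $j$,
\[
\tilde g(s)=\frac1{2\pi}\int_\Omega\tilde\chi(s+i\xi)\,d\xi,\qquad |\tilde\chi(s)|\le C_je^{|\Re s|}(1+|s|)^{-j}.
\]
It follows that
\begin{equation}\label{gbounds}
\tilde g(s)=O\bigl(e^{|\Re s|}\bigr),\qquad \tilde g(s)=O_j\bigl(e^{|\Re s|}\,T\dist(s,i\Omega)^{-j}\bigr).
\end{equation}
It also follows, by Fourier inversion, that $\tilde g(-i\xi)=1+O(H^{-1})$ when $\bigl||\xi|-T\bigr|\le H/3$. So if $\mathcal G$ denotes convolution with $g$, then $\|\mathcal G\|=O(1)$ and $\|(\mathcal G-1)\Pi\|=O(H^{-1})$.

Let
\[
(\cH f)(x)=\sum_{\ell\le4L+1}\Lambda(\ell)f(\ell-x).
\]
This operator has norm at most $e^{5L}$ by \eqref{Lambda}. With $e^\phi$ and $e^\psi$ extended by zero, we have $M=e^\phi\cH e^\psi$. Using $e^\psi\Pi\simeq\Pi e^\psi$ and $\|\Pi e^\psi\|_2\le e^{CL}H^{1/2}$, we obtain
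\begin{equation}\label{insert}
M\Pi\simeq e^\phi\cH\Pi e^\psi\simeq e^\phi\cH\mathcal G\Pi e^\psi\simeq e^\phi\cH\mathcal Ge^\psi\,\Pi .
\end{equation}
The operator $e^\phi\cH\mathcal Ge^\psi$ is an integral operator on $I$ with kernel $e^{\phi(x)}w(x+y)e^{\psi(y)}$. Here, by Lemma \ref{trace},
\[
w(z)=\sum_\ell\Lambda(\ell)g(\ell-z)=\sum_\rho\tilde g(\rho)e^{\rho z},\qquad 2L\le z\le4L .
\]
Since $e^{\rho(x+y)}=e^{\rho x}e^{\rho y}$, the zeros in the region \eqref{region} contribute an operator of rank at most $\cN$, whatever their multiplicities.

We estimate the other zeros by \eqref{gbounds}. For $2L\le z\le4L$, the factor $e^{z\Re\rho+|\Re\rho|}$ is always at most $e^{5L}$. It is at most $e^{-AL}=T^{-3}$ when $\Re\rho<-A$.
\begin{itemize}
\item[1.] The $O(T^3)$ zeros with $|\rho|\le4T$ and $\Re\rho<-A$ contribute $O(1)$ to $w(z)$.
\item[2.] The zeros with $|\rho|\le4T$ and $\bigl||\Im\rho|-T\bigr|>H$ have distance at least $H/3$ from $i\Omega$. They contribute $O(e^{5L}T^4H^{-j})$, which is $O(e^{5L})$ if $j\theta\ge4$.
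\item[3.] The zeros with $|\rho|>4T$ have distance at least $|\rho|/2$ from $i\Omega$. They contribute $O\bigl(e^{5L}T\sum_{|\rho|>4T}|\rho|^{-4}\bigr)=O(e^{5L})$.
\end{itemize}
These zeros therefore contribute an operator of Hilbert--Schmidt norm at most $e^{CL}$. The proposition follows from \eqref{insert}. \qed

\subsubsection{Proof of Proposition \ref{scaling}}

Divide $I$ into equal cells of length $d$, to be chosen later. The constants in this proof do not depend on $d$. Let $\E$ denote averaging over each cell. Write $\bu=(\phi,\psi)$, and write $\bD[\bu]=(D_1,D_2)$ for the corresponding functions in \eqref{defD}. Norms and inner products of such pairs are those of $L^2(I)^2$.

On the finite dimensional space of pairs that are constant on each cell, consider
\begin{align*}
\Phi(\bu)&=\sum_\alpha\int_\alpha\log\det(1+M_BM_B^*)\,dB,\\
\Psi(\bu)&=\Phi(\bu)+\eta\int_I\Bigl(\frac{\phi^2+\psi^2}{L}-2\phi-2\psi\Bigr).
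\end{align*}
By the Cauchy--Binet formula, $\det(1+M_BM_B^*)$ is $1$ plus the sum of the squares of all minors of $M_B$. Each such square is a nonnegative constant times the exponential of a linear function of $\bu$. Hence $\Phi$ is nonnegative and convex.

The derivative of $\log\det(1+M_BM_B^*)$ with respect to the value $\phi(x)$ is twice the $(x,x)$ entry of $M_BM_B^*(1+M_BM_B^*)^{-1}$. The derivative with respect to $\psi(y)$ is twice the $(y,y)$ entry of $M_B^*(1+M_BM_B^*)^{-1}M_B$. So the gradient of $\Phi$ is $2\E\bD[\bu]$. By convexity,
\begin{equation}\label{monotone}
\langle\E\bD[\bu']-\E\bD[\bu],\,\bu'-\bu\rangle\ge0 .
\end{equation}
The function $\Psi$ is smooth and tends to infinity at infinity, so it has a minimizer $\bu$. The minimizer satisfies
\begin{equation}\label{EL}
\E D_1=\eta\Bigl(1-\frac\phi L\Bigr),\qquad \E D_2=\eta\Bigl(1-\frac\psi L\Bigr).
\end{equation}
We check in three steps that it has the required properties.

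\medskip
\noindent\textbf{1.} \emph{The size of the weights.} Since $D_1,D_2\ge0$, equation \eqref{EL} gives $\phi,\psi\le L$. By \eqref{Lambda} it follows that
\[
D_1(x)\le\sum_\alpha\row M_\alpha(x)\le e^{2\phi(x)+12L}.
\]
On a cell where $\phi<0$ we have $\E D_1>\eta$, and hence $e^{2\phi+12L}>\eta$. The same reasoning applies to $\psi$. For large $L$ we therefore have
\begin{equation}\label{apriori}
-12L\le\phi,\psi\le L,\qquad 0\le\E D_1,\ \E D_2\le13\eta .
\end{equation}

\medskip
\noindent\textbf{2.} \emph{The lower bound for $m$.} Suppose that $m<\eta L/100$. By \eqref{EL}, each of the sets $\{\phi<0\}$ and $\{\psi<0\}$ then has measure less than $L/100$.

Let $G_\alpha$ contain a length $\ell\in[3L-1,3L]$. The set of $x\in I$ with
\[
\ell-x\in I,\qquad \phi(x)\ge0,\qquad\psi(\ell-x)\ge0
\]
has measure at least $L/2$. If a block $B$ contains such a point, then $M_B$ has an entry at least $\ell_0$, and hence a singular value at least $\ell_0$. Blocks have $O(L^r)$ points, so by \eqref{disint} the centres of these blocks have measure at least $cL^{1-r}$. Thus $\|Y_\alpha\|_\tau^2\ge c'L^{1-r}$, with $c'>0$ depending only on $X$.

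By Lemma \ref{arith}(v), summing over $\alpha$ gives $m\ge c'L^2$. For large $L$ this is a contradiction. Hence $m\ge\eta L/100$.

\medskip
\noindent\textbf{3.} \emph{The variation of $D_1$ and $D_2$ within cells.} For a pair of functions on $I$, extended by zero, put
\[
\sigma_t(f_1,f_2)=\bigl(f_1(\cdot+t),f_2(\cdot-t)\bigr)\big|_I .
\]
We claim that for all measurable pairs $\bu_1,\bu_2$ with values in $[-12L,L]$,
\begin{align}
\|\bD[\bu_1]-\bD[\bu_2]\|&\le e^{CL}\|\bu_1-\bu_2\|,\label{lip}\\
\|\bD[\sigma_t\bu_1]-\sigma_t\bD[\bu_1]\|&\le e^{CL}|t|^{1/2}.\label{cov}
\end{align}

To see this, note that $\row Y_\alpha(x)$ is a smooth function of the finitely many values $\phi(x+v)$ and $\psi(v-x)$, where $v\in G_\alpha$ and $\hgt(v)\le CL$. This function and its first derivatives are bounded by $e^{CL}$. Its form depends on $x$ only through the shape of the block containing $x$ and of the set of adjacent columns. By Lemma \ref{blocks}, the form changes at no more than $e^{CL}$ points of $I$. The same is true of $\col Y_\alpha(y)$, as a function of the values $\phi(v-y)$ and $\psi(y+v)$.

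The bound on the derivatives gives \eqref{lip}. Applying $\sigma_t$ to the weights has the same effect on the listed values as replacing $x$ by $x+t$ and $y$ by $y-t$. So the two pairs compared in \eqref{cov} agree, except within distance $|t|$ of a point where the form changes or of an endpoint of $I$. The exceptional set has measure at most $e^{CL}|t|$, and \eqref{cov} follows.

Now let $\bu'=\sigma_{\pm d}\bu$. This pair is constant on cells, and $\sigma_{\pm d}$ commutes with $\E$. By \eqref{cov}, $\bu'$ satisfies \eqref{EL} up to an error of norm at most $e^{CL}d^{1/2}$. Subtracting the equation for $\bu$, we get
\[
\Bigl\|\E\bD[\bu']-\E\bD[\bu]+\frac\eta L(\bu'-\bu)\Bigr\|\le e^{CL}d^{1/2}.
\]
Taking the inner product with $\bu'-\bu$ and using \eqref{monotone} gives $\|\bu'-\bu\|\le e^{CL}d^{1/2}$.

Since $\bu$ is constant on cells, the same bound holds for $\|\sigma_t\bu-\bu\|$ whenever $|t|\le d$. By \eqref{lip} and \eqref{cov}, it then holds for $\|\sigma_t\bD[\bu]-\bD[\bu]\|$ as well. Consequently
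\[
\|\bD[\bu]-\E\bD[\bu]\|^2\le\frac1d\int_{-d}^d\|\sigma_t\bD[\bu]-\bD[\bu]\|^2\,dt\le e^{CL}d .
\]
Choose $d$, with $L/d$ an integer, so that the right side lies between $1/2$ and $1$. There are then at most $e^{CL}$ cells, so $e^\phi$ and $e^\psi$ are tame. Finally, by \eqref{apriori},
\[
\int_ID_i^2=\int_I(\E D_i)^2+\int_I(D_i-\E D_i)^2\le169\eta^2L+1\le400\eta^2L
\]
for $i=1,2$ and large $L$. \qed

\appendix

\section{The trace formula}\label{apptrace}

We prove Lemma \ref{trace}. The Euler product gives $Z'/Z(s)=\sum_\ell\Lambda(\ell)e^{-s\ell}$ for $\Re s>\delta$. Differentiate twice and compare with the Hadamard factorization provided by (F1). This gives
\begin{equation}\label{hadamard}
\sum_\ell\ell^2\Lambda(\ell)e^{-s\ell}=\sum_\rho\frac{2}{(s-\rho)^3},\qquad \Re s=2 .
\end{equation}
On this line both series converge absolutely, and $\sum_\rho|s-\rho|^{-3}=O(|s|^3)$.

Let $F(s)=\int t^{-2}f(t)e^{st}dt$. Since $f$ is smooth and supported in $(0,\infty)$, the entire function $F$ decays faster than any power of $|s|$ in the half plane $\Re s\le2$. Multiply \eqref{hadamard} by $F(s)/(2\pi i)$ and integrate term by term along $\Re s=2$. By Fourier inversion, the left side gives $\sum_\ell\Lambda(\ell)f(\ell)$. On the right side, closing the contour to the left in each term gives $F''(\rho)=\int f(t)e^{\rho t}dt$. \qed

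\section{Arithmetic of the length spectrum}\label{apparith}

We prove Lemma \ref{arith}. The facts about heights that we use can be found in \cite[Chapter 1]{BG}.

Lift the free group $\Gamma$ to $\mathrm{SL}_2(\R)$. We first arrange that all matrix entries are algebraic. Conjugate so that the first generator $\gamma_1$ is diagonal. Its two entries are distinct algebraic numbers. The diagonal entries of any $\gamma\in\Gamma$ are determined by $\tr\gamma$ and $\tr\gamma_1\gamma$, so they are algebraic too.

The second generator $\gamma_2$ has no fixed point in common with $\gamma_1$. So its off-diagonal entries are nonzero, and their product is algebraic. After a diagonal conjugation one of them is $\pm1$, and then both are algebraic. The diagonal entries of $\gamma\gamma_2$ now show that the off-diagonal entries of every $\gamma$ are algebraic.

Let $k\subset\R$ be a number field containing the entries of the generators. Let $\cS$ be a finite set of places of $k$, including the archimedean ones, outside which these entries are integral. Put $r=2\,\#\cS$. Let $k_\alpha$ run over the distinct fields with $k\subset k_\alpha\subset\R$ and $[k_\alpha:k]\le2$. Define
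\[
G_\alpha=\{2\log u:\ u>0\text{ is an $\cS$-unit of }k_\alpha,\text{ and }N_{k_\alpha/k}(u)=1\text{ if }k_\alpha\ne k\}.
\]
For $v=2\log u$ put $\hgt(v)=h(u)$, the absolute logarithmic Weil height.

\medskip
\noindent(i) If $\gamma$ has translation length $\ell$, then $u=e^{\ell/2}$ satisfies $u+u^{-1}=|\tr\gamma|$, which is an $\cS$-integer of $k$. So $u$ is an $\cS$-unit of $k(u)$. If $u\notin k$, its conjugate over $k$ is $u^{-1}$. Thus $\ell$ lies in some $G_\alpha$. At each place, the eigenvalues of $\gamma$ are bounded by the product of the operator norms of the letters in a word for $\gamma$. By (F3), $h(u)=O(\ell)$.

\medskip
\noindent(ii) Suppose that $\sum_iv_i=0$, where $v_i=2\log u_i\in G_{\alpha_i}$ and the $\alpha_i$ are distinct. The compositum of the fields $k_{\alpha_i}$ is Galois over $k$. An element $\sigma$ of its Galois group acts by $\sigma(u_i)=u_i^{\chi_i(\sigma)}$. Here $\chi_i$ is the quadratic character attached to $k_{\alpha_i}$, or the trivial character if $k_{\alpha_i}=k$.

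Applying $\sigma$ to $\prod_iu_i=1$ gives $\sum_i\chi_i(\sigma)v_i=0$ for every $\sigma$. The characters $\chi_i$ are distinct, hence linearly independent. So every $v_i$ vanishes.

\medskip
\noindent(iii) The field $k_\alpha$ has at most $r$ places $w$ above $\cS$. Let $n_w$ be their local degrees. By the product formula, an $\cS$-unit $u$ has
\[
h(u)=\frac1{2[k_\alpha:\mathbb Q]}\sum_wn_w\bigl|\log|u|_w\bigr| .
\]
This is a norm of the vector $(\log|u|_w)_w$. By Kronecker's theorem it vanishes only at roots of unity, and so, for positive $u$, only at $u=1$. By Northcott's theorem there are finitely many algebraic numbers of degree at most $2[k:\mathbb Q]$ and height at most $1$. This gives a lower bound $h_0$ that does not depend on $\alpha$.

\medskip
\noindent(iv) The number $u=e^{v/2}\ne1$ has degree at most $16[k:\mathbb Q]$ and height at most $4x$. Liouville's inequality gives
\[
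|u-1|\ge\exp\bigl(-16[k:\mathbb Q](4x+\log2)\bigr).
\]
Since $|v|\ge\min(1,|u-1|)$, the claim follows after enlarging $C_0$.

\medskip
\noindent(v) By (F2), at least $ce^{3\delta L}/L$ primitive closed geodesics have length in $[3L-1,3L]$. The main term in (F2) is continuous, so any single length in this interval is shared by $O(e^{3\beta L})$ of them. There are therefore exponentially many distinct lengths in the interval. By (i) and \eqref{packing}, each $G_\alpha$ contains only $O(L^r)$ of them. \qed

\section{Construction of the blocks}\label{appblocks}

We prove Lemma \ref{blocks}. Let $V=\{v\in G_\alpha:0<\hgt(v)\le R\}$. This is a symmetric set with $O(L^r)$ elements. By Lemma \ref{arith}(iv), each of them has $|v|\ge e^{-C_0R}$.

Divide $I$ into intervals $I_1,\dots,I_n$ of length less than $e^{-C_0R}$, with $n\le e^{CL}$. Define successively
\[
E_j=I_j\setminus\bigl((E_1\cup\dots\cup E_{j-1})+V\bigr),\qquad E=E_1\cup\dots\cup E_n .
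\]
No two points of $E$ differ by an element of $V$. For points of the same $E_j$ this is because they are too close, and for points of different sets it holds by construction. Also, every $x\in I$ satisfies $x+v\in E$ for some $v\in V\cup\{0\}$. Fix an ordering of $V\cup\{0\}$, and put $z_\alpha(x)=x+v$ for the first such $v$.

It remains to count the jumps of $z_\alpha(x)-x$. By induction, each boundary point of $E_j$ is an endpoint of some $I_i$ translated by an element of $G_\alpha$ of height at most $(j-1)R$. Each jump therefore occurs at an endpoint translated by an element of height at most $nR$. By \eqref{packing}, there are at most
\[
(n+1)(1+2nR/h_0)^r\le e^{CL}
\]
such points. \qed

\end{document}
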